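\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remarks}[lemma]{Remarks}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{definitions}[lemma]{Definitions}
\newtheorem{problem}[lemma]{Problem}

\newcommand{\MM}{\mathbb{M}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\by}{\mathbf{y}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fin}{Fin}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Regular rings with prescribed refinement monoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every countable tame conical refinement monoid is the monoid $V(R)$ of a von Neumann regular algebra $R$ over any prescribed field. Over countable fields we also realize a large class of wild monoids, namely all countable almost unperforated conical refinement monoids in which properly infinite elements lift modulo ideals. As consequences, we determine the countable monoids that occur for purely infinite regular rings, simple or not, and we show that every countable almost unperforated interpolation group with order-unit is $K_0$ of a unit-regular ring.
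\end{abstract}

\maketitle

\section*{Introduction}

The monoid $V(R)$ of a ring $R$ records how its finitely generated projective modules decompose. When $R$ is (von Neumann) regular, $V(R)$ is a conical refinement monoid, and it governs much of the structure of $R$. For instance, Aranda Pino, Goodearl, Perera and Siles Molina showed that a regular ring is purely infinite exactly when all nonzero elements of $V(R)$ are properly infinite \cite{AGPS}, and they obtained further results on rings from arguments in refinement monoids. To travel in the other direction, one needs an answer to the \emph{realization problem} posed by Goodearl \cite{G3}: which conical refinement monoids come from regular rings? Wehrung found a counterexample of cardinality $\aleph_2$ \cite{W2}, and the problem has since been studied for countable monoids (see the survey \cite{A1}).

The classical positive answer concerns dimension groups, which are realized by ultramatricial algebras \cite{EHS,G1}. Ara, Goodearl and Pardo settled the purely infinite simple case \cite{AGP}, and Ara and Brustenga the case of graph monoids \cite{AB}. Building on \cite{A2}, Ara, Bosa and Pardo realized all finitely generated conical refinement monoids, over any field \cite{ABP}. For recent work on the approach through graphs, see \cite{ABCPV}. Direct limits of finitely generated refinement monoids are called \emph{tame}, and all other refinement monoids \emph{wild} \cite{AG1}. The tame case does not follow formally from \cite{ABP}, because the connecting maps must be realized too. The wild case presents a further difficulty: Ara and Goodearl studied a countable wild monoid that is realizable over every countable field but over no uncountable one \cite{AG2}.

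We show here that all countable tame conical refinement monoids are realizable over every field (Theorem \ref{tame}). The same construction realizes, over every countable field, all countable almost unperforated conical refinement monoids in which properly infinite elements lift modulo ideals (Theorem \ref{main}). This class contains the tame monoids and the wild monoid just mentioned. The lifting condition is automatic for simple monoids, for cancellative monoids, and for monoids whose nonzero elements are all properly infinite. We do not settle the realization problem for arbitrary countable monoids.

In Section 2 we isolate the properties of ``infinitely small'' elements that we need. They hold in tame monoids, and in the ultrapowers of the monoids of Theorem \ref{main}. Section 3 proves a version of Shen's criterion for dimension groups that does not require cancellation: any finite system of equations can be made to hold for formal reasons in a finite \emph{chart}.

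Section 4 builds regular rings from Toeplitz operators with rational symbols. Such operators underlie Bergman's examples \cite[Examples 4.26 and 5.10]{G1}, and our passage to a rational closure follows an idea of \cite{AGP,AB}. One variable suffices here, since each relation in the monoid can be carried by its own point of the affine line.

Section 5 constructs the maps between these rings. A transcendental translation of the line keeps old and new relations from interfering. In the wild case, some infinite-dimensional spaces must also be replaced by finite-dimensional ones, a device related to constructions of Chuang and Lee \cite{CL} and of Ara and Goodearl \cite{AG2}. This can be done for only finitely many ring elements at a time, which is why the field must then be countable. The realization theorems are proved in Section 6.

\section{Preliminaries}

Monoids are abelian, and $\NN=\{0,1,2,\dots\}$. For an integer vector $h$, we write $h=h^+-h^-$ for its decomposition into positive and negative parts. Rings need not be unital. We denote by $\MM_\infty(R)$ the ring of infinite matrices over $R$ with finitely many nonzero entries, and by $V(R)$ the monoid of equivalence classes of its idempotents. For unital $R$, we identify these with isomorphism classes of finitely generated projective right modules.

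\begin{definitions}
Let $M$ be a monoid. We write $x\le y$ if $y=x+z$ for some $z$. The monoid is \emph{conical} if $x+y=0$ forces $x=y=0$. It is a \emph{refinement monoid} if every equation $\sum_ix_i=\sum_jy_j$ admits elements $z_{ij}$ with $x_i=\sum_jz_{ij}$ and $y_j=\sum_iz_{ij}$.

An \emph{ideal} is a submonoid that is closed downwards, and $I(x)$ is the ideal generated by $x$. The quotient $M/I$ identifies $x$ and $y$ when $x+a=y+b$ for some $a,b\in I$, and it is conical. In a refinement monoid, sums of ideals are ideals, and ideals and quotients again have refinement.

We call $M$ \emph{separative} if $a+c=b+c$ with $c\in I(a)\cap I(b)$ implies $a=b$. It is \emph{unperforated} if $nx\le ny$ implies $x\le y$, and \emph{almost unperforated} if $(n+1)x\le ny$ implies $x\le y$, for all $n\ge1$.

A nonzero element $p$ is \emph{properly infinite} if $2p\le p$. An element $o$ is \emph{idempotent} if $2o=o$; in that case $x+o=x$ whenever $o\le x$. If $p=2p+w$, then $o=p+w$ is an idempotent with $o\le p\le o$.
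\end{definitions}

The next lemma collects standard consequences of refinement.

\begin{lemma}\label{basic}
Let $M$ be a refinement monoid and $n\ge1$.
\begin{enumerate}[{\rm (i)}]
\item If $2nk\le y+z$, then $k=k'+k''$ with $nk'\le y$ and $nk''\le z$.
\item If $x+y=x+z$, then $y=a+y'$ and $z=a+z'$, where $x+y'=x+z'$ and $ny',nz'\le x$.
\item If $\bar u=\sum_in_i\bar p_i$ in a quotient $M/I$, then there are $p_i'\le p_i$ with $\bar p_i'=\bar p_i$ and $\sum_in_ip_i'\le u$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By \cite[1.9]{W1}, we have $k=k_0+\dots+k_{2n}$ with $\sum ik_i\le y$ and $\sum(2n-i)k_i\le z$. Take $k'=\sum_{i\ge n}k_i$ and $k''=\sum_{i<n}k_i$.

(ii) Refinement gives $x=x_1+y_1=x_1+z_1$, $y=a_1+y_1$ and $z=a_1+z_1$. Repeat this with the equation $x_1+y_1=x_1+z_1$, and so on. Then $x=x_n+y_n+\dots+y_1\ge ny_n$, and likewise $x\ge nz_n$. Take $y'=y_n$ and $z'=z_n$.

(iii) This is \cite[Lemma 6.4]{AGPS}, whose proof also gives $p_i'\le p_i$.
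\end{proof}

We shall use the following two theorems. The first is Shen's condition for dimension groups.

\begin{theorem}\label{shen}
{\rm(\cite{EHS}; see \cite[Chapter 3]{G2})} Let $\sum_va_vx_v=\sum_vb_vx_v$, with $a_v,b_v\in\NN$, be an equation in an unperforated, cancellative, conical refinement monoid. Then there are finitely many elements $p_i$ and numbers $\rho_{vi}\in\NN$ such that $x_v=\sum_i\rho_{vi}p_i$ for all $v$ and $\sum_va_v\rho_{vi}=\sum_vb_v\rho_{vi}$ for all $i$.
\end{theorem}

\begin{theorem}\label{bergman}
{\rm\cite[Theorem 5.2]{Ber}} Let $S$ be a unital algebra over a field, and let $P,Q$ be nonzero finitely generated projective $S$-modules. If $L$ is the algebra obtained by adjoining a universal isomorphism between $P$ and $Q$, then $V(L)$ is the quotient of $V(S)$ by the relation $[P]=[Q]$.
\end{theorem}

The argument below is familiar from the fundamental theorem of algebraic $K$-theory.

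\begin{lemma}\label{laurent}
Let $L$ be a unital ring and $\mu\colon V(L)\to M$ a homomorphism to a separative monoid. If finitely generated projective $L$-modules $P,Q$ become isomorphic over the Laurent series ring $L((z))$, then $\mu[P]=\mu[Q]$.
\end{lemma}

\begin{proof}
Multiplying an isomorphism by a power of $z$, we may identify $P((z))$ with $Q((z))$ so that $z^nQ[[z]]\subseteq P[[z]]\subseteq Q[[z]]$ for some $n$. As an $L$-module, $P[[z]]$ is a direct summand of $P((z))$, and hence of $Q[[z]]$. Thus $C=Q[[z]]/P[[z]]$ is a direct summand of $Q[[z]]/z^nQ[[z]]\cong Q^n$. The two evident filtrations of $Q[[z]]/zP[[z]]$ give $P\oplus C\cong Q\oplus C$. In particular $[P]\in I([Q])$, and by symmetry $[Q]\in I([P])$. Now apply $\mu$ and cancel $\mu[C]$.
\end{proof}

\section{Small elements in refinement monoids}

\begin{definition}
Let $M$ be a conical refinement monoid. Given a relation $\ll$ on $M$, put $J(x)=\{k\mid k\ll x\}$. We call $\ll$ a \emph{smallness relation} if the following hold.
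\begin{enumerate}[(S1)]
\item Each $J(x)$ is an ideal whose elements are all $\le x$, and $J(x+y)=J(x)+J(y)$.
\item If $x+y=x+z$, then $y=a+y'$ and $z=a+z'$, where $x+y'=x+z'$ and $y',z'\ll x$.
\item Each quotient $I(u)/J(u)$ is unperforated.
\item If $y\ll y+c$, then $y\in I(o+c)$ for some idempotent $o\le y$.
\end{enumerate}
\end{definition}

By (S1), $x\in I(y)$ implies $J(x)\subseteq J(y)$. By (S2), the monoid $I(u)/J(u)$ is cancellative. Applying (S2) to $o+o=o+0$, we see that $o\ll o$ for every idempotent $o$. Hence every idempotent in $I(x)$ belongs to $J(x)$.

We give two sources of smallness relations. The first is \emph{absorption}, where $k\ll x$ means $x+k\le x$. For this relation, $J(x)$ is the monoid version of the ideal $K(a)$ of \cite[Section 2]{AGPS}.

\begin{proposition}\label{absorption}
Let $M$ be a conical refinement monoid. If $M$ is tame, or if all its nonzero elements are properly infinite, then absorption is a smallness relation on $M$.
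\end{proposition}

\begin{proof}
In the second case $J(x)=I(x)$, and the axioms follow at once from refinement.

Tame monoids are unperforated \cite{Bro,AG1}, and this property passes to ideals and quotients. This gives (S3). The other axioms pass to direct limits, so we check them in a finitely generated refinement monoid.

Fix $x$, and let $g$ be a generator with $x=ng+w_n$ for all $n$. By Dickson's lemma, $w_n\le w_m$ for some $n<m$, and then $x+g\le mg+w_n\le x$. Since $J(x)$ is an ideal and there are finitely many generators, it follows that, for large $n$, the inequality $nk\le x$ implies $k\ll x$. Now (S1) and (S2) follow from Lemma \ref{basic}(i),(ii).

Let $y\ll y+c$. Starting from $y_0=y$ and $c_0=c$, use (S1) repeatedly to write $y_n=y_{n+1}+c_{n+1}$ with $y_{n+1}\ll y_n$ and $c_{n+1}\ll c_n$. There are only finitely many ideals, so $I(y_{n+1})=I(y_n)$ for some $n$. Then $2y_{n+1}\le y_{n+1}$ and $y\le y_{n+1}+(n+1)c$, which gives (S4).
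\end{proof}

\begin{definition}
We say that \emph{properly infinite elements lift} in $M$ if, whenever $2y\le y+c$, there is an element $p\le y$ with $2p\le p$ and $y\in I(p+c)$. Equivalently, if $y$ is properly infinite modulo an ideal $I$, then some properly infinite $p\le y$ generates the same ideal as $y$ modulo $I$.
\end{definition}

Let $M^*$ be the ultrapower of $M$ along a free ultrafilter on $\NN$. We use two standard facts. First, $M^*$ is an elementary extension of $M$. Second, it is \emph{countably saturated}: a countable system of equations and inequalities in finitely many unknowns is solvable in $M^*$ provided each finite subsystem is.

\begin{proposition}\label{ultra}
Let $M$ be an almost unperforated conical refinement monoid in which properly infinite elements lift. For $k,x\in M^*$, let $k\ll x$ mean that $nk\le x$ for all $n\in\NN$. Then $\ll$ is a smallness relation on $M^*$.
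\end{proposition}

\begin{proof}
The monoid $M^*$ is conical, almost unperforated and has refinement. If $k,k'\ll x$, then $3n(k+k')\le2x$ for all $n$, whence $k+k'\ll x$. Thus $J(x)$ is an ideal. The rest of (S1), and (S2), follow from Lemma \ref{basic}(i),(ii) by saturation.

By (S2), the monoid $I(u)/J(u)$ is cancellative, so it is the positive cone of an interpolation group. Suppose that $n\bar x\le n\bar y$ in it, with $n\ge2$. Write $\bar x=z_1+\dots+z_n$ with $z_i\le\bar y$, and interpolate $z_i\le z\le\bar x,\bar y$. Then $x_1=\bar x-z$ and $y_1=\bar y-z$ satisfy $nx_1\le ny_1$ and $nx_1\le(n-1)\bar x$. After $j$ such steps we have $\bar x\le\bar y+x_j$ and $n^jx_j\le(n-1)^j\bar x$. Hence there is $k\in M^*$ with
\[
x\le y+k,\qquad n^jk\le(n-1)^j(x+u).
\]
Given $m$, almost unperforation yields $mk\le x+u$ once $j$ is large. By saturation, $x\le y+k$ for some $k\in J(x+u)=J(u)$. This proves (S3).

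Finally, let $2y\le y+c$ in $M$. Choose $p\le y$ and $n\ge1$ with $2p\le p$ and $y\le p+nc$. Then $(n+1)y\le y+nc\le n(p+2c)$, so $y\le p+2c$. In this uniform form the lifting property passes to $M^*$, and it implies (S4).
\end{proof}

\emph{From here to the end of Section 5, $M$ is a conical refinement monoid with a smallness relation.}

\begin{lemma}\label{flux}
Let $z_1,\dots,z_n,a,b\in M$, and suppose that $\sum_iz_i+a=\sum_iz_i+b$.
\begin{enumerate}[{\rm (i)}]
\item There are $g_i,g_i'\ll z_i$ with $z_i+g_i=z_i+g_i'$ and $a+\sum_ig_i'=b+\sum_ig_i$.
\item If $a=\sum_ia_i$ and $b=\sum_ib_i$ with $a_i,b_i\ll z_i$, then there are $e_{ij}\in J(z_i)\cap J(z_j)$ such that, for all $i$,
\[
z_i+a_i+\sum_je_{ij}=z_i+b_i+\sum_je_{ji}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Put $w=\sum_{i<n}z_i$. By (S2), $w+a=c+g_n$ and $w+b=c+g_n'$, with $g_n,g_n'$ as required. Then $w+a+g_n'=w+b+g_n$, and induction applies.

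(ii) Refine the equation $\sum_i(b_i+g_i)=\sum_i(a_i+g_i')$, so that $b_i+g_i=\sum_je_{ij}$ and $a_i+g_i'=\sum_je_{ji}$. Both sides of the required equation then equal $z_i+g_i+a_i+b_i$.
\end{proof}

\begin{lemma}\label{sep}
\begin{enumerate}[{\rm (i)}]
\item $M$ is separative.
\item An idempotent in a sum of ideals $I_1+\dots+I_n$ is a sum of idempotents $o_j\in I_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $a+w=b+w$ with $w\in I(a)\cap I(b)$. By (S2), $a=c+e$ and $b=c+e'$, where $e,e'\ll w$ and $w+e=w+e'$. Since $e\ll e+c$, (S4) gives an idempotent $o\le e$ such that $x=o+c$ generates $I(a)$. As $o\le a$ and $o\le b$, we have $a=x+e$ and $b=x+e'$.

If $w\ll a$, then $w\le x$, and so $a=b$. In general, $w\le nx$ for some $n$, so $nx+e=nx+e'$. Apply Lemma \ref{flux}(i) with all $z_i=x$. With $k=\sum_ig_i'$, we get $a+k=b+k$ and $k\ll x$. The case already treated now gives $a=b$.

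(ii) It suffices to treat $n=2$. Write the idempotent as $o=y+z$ with $y\in I_1$ and $z\in I_2$. Since $y\ll o$, there is an idempotent $o_1\le y$ with $I(o)=I(o_1+z)$. Then $z\ll z+o_1$, so there is an idempotent $o_2\le z$ with $I(o)=I(o_1+o_2)$. Idempotents generating the same ideal absorb one another, and hence are equal.
\end{proof}

\section{Charts}

\begin{definitions}
A \emph{chart} is a finite set $Q$ of \emph{vertices}, each with a nonzero \emph{value} $x_q\in M$ and a \emph{level} in $\NN$. Write $c<q$ if $c$ has lower level than $q$ and $x_c\ll x_q$. This is a strict partial order. We regard the vertices as a basis of $\ZZ^Q$, and put $x(a)=\sum_qa(q)x_q$ for $a\in\NN^Q$. If a construction calls for a vertex of value $0$, we omit that vertex and use the zero vector in its place.

Let $D_q$ consist of all $c<q$, together with $q$ itself if $x_q$ is idempotent, and set
\[
H_q=\{h\in\ZZ^{D_q}\mid x_q+x(h^+)=x_q+x(h^-)\}.
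\]
By separativity, $H_q$ is a group, and it contains $a-b$ whenever $a,b\in\NN^{D_q}$ and $x_q+x(a)=x_q+x(b)$. If $c<q$, then $D_c\subseteq D_q$ and $H_c\subseteq H_q$.

For $a\in\NN^Q$, let $\langle a\rangle$ be the lower set generated by $\supp a$. Put
\[
D(a)=\bigcup_{q\in\supp a}D_q,\qquad H(a)=\sum_{q\in\supp a}H_q .
\]
These depend only on $\langle a\rangle$. We write $a\approx b$ if $\langle a\rangle=\langle b\rangle$ and $a-b\in H(a)$.

A \emph{subdivision} from $Q$ to a chart $Q'$ is an additive map $\alpha\colon\NN^Q\to\NN^{Q'}$ that preserves values and satisfies
\[
\supp\alpha c\subseteq D(\alpha q)\quad(c\in D_q),\qquad\alpha H_q\subseteq H(\alpha q)
\]
for all $q\in Q$. Subdivisions are closed under composition and preserve $\approx$. Any map $Q\to Q'$ that preserves values and the relation $<$ gives a subdivision. In particular, we may always add vertices.
\end{definitions}

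\begin{lemma}\label{chartflux}
Let $w,a,b\in\NN^Q$, where $a,b$ are supported in $D(w)$ and $x(w+a)=x(w+b)$. Assume that the vertices in $\supp w$ have positive level. Then, after adding vertices of level $0$, we have $a-b\in H(w)$.
\end{lemma}

\begin{proof}
Write $w=\sum_iq_i$, $a=\sum_ia_i$ and $b=\sum_ib_i$, with $a_i,b_i$ supported in $D_{q_i}$. Add the elements $e_{ij}$ of Lemma \ref{flux}(ii) as vertices. The vectors $a_i-b_i+\sum_j(e_{ij}-e_{ji})$ lie in $H_{q_i}$, and their sum is $a-b$.
\end{proof}

Say that a subdivision \emph{keeps} a vertex if it sends it to a single vertex.

\begin{lemma}\label{split}
Let $Q$ be a chart.
\begin{enumerate}[{\rm (i)}]
\item Let $x_q=y+z$, where $y$ and $z$ are idempotent if $x_q$ is. There is a subdivision that sends $q$ to a sum $q_1+q_2$ of vertices with values $y,z$, and keeps all vertices outside $\langle q\rangle$.
\item Let $w\in\NN^Q$, and let $I_1,\dots,I_n$ be ideals with $x(w)\in\sum_jI_j$. There is a subdivision $\alpha$, keeping all vertices outside $\langle w\rangle$, such that each vertex in $\supp\alpha w$ has its value in some $I_j$.
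\end{enumerate}
In both cases, every vertex is sent to a sum of vertices of its own level.
\end{lemma}

\begin{proof}
Suppose that (i) holds for vertices of level at most $m$. Then (ii) holds when $w$ is supported in those levels. Indeed, split the vertices in the support of the current image of $w$, working from the highest level down, and use Lemma \ref{sep}(ii) for idempotent values. Splitting a vertex affects no other vertex of the same or higher level, so the process ends. Only vertices in the lower set generated by the image of $w$ are affected.

We prove (i) by induction on the level of $q$. By the preceding paragraph, we may apply (ii) to $\sum_{c<q}c$ and the ideals $J(y)$, $J(z)$. To the resulting chart add vertices $q_1,q_2$, with values $y,z$ and with the level of $q$. Redefine the image of $q$ to be $q_1+q_2$, and call the resulting map $\alpha$.

The conditions for a subdivision still hold at the vertices $c<q$. They hold at every kept vertex, because $\alpha$ preserves levels and values. At $q$, the condition on supports holds by construction. It remains to arrange that $\alpha H_q\subseteq H_{q_1}+H_{q_2}$. If $q$ has level $0$, then either $H_q=0$, or $x_q$ is idempotent and $H_q=\ZZ q$, so the inclusion is clear. Otherwise, apply Lemma \ref{chartflux} to $q_1+q_2$, $\alpha h^+$ and $\alpha h^-$, for each $h$ in a finite generating set of $H_q$.
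\end{proof}

In what follows, an \emph{equation} is an equality between two linear forms with coefficients in $\NN$. Inequalities are expressed as equations by adding unknowns.

\begin{theorem}\label{charts}
Let $y_1,\dots,y_n\in M$ satisfy a finite system of equations. Then there are a chart $Q$ and vectors $a_i\in\NN^Q$ with $x(a_i)=y_i$ that satisfy the same system with $\approx$ in place of $=$.
\end{theorem}

\begin{proof}
Start from a chart whose vertices have the values $y_i$. Since subdivisions preserve $\approx$, it is enough to prove the following: if $x(a)=x(b)=u$ in a chart $Q$, then $\beta a\approx\beta b$ for some subdivision $\beta$.

Let $T$ be the set of vertices $v\in\supp(a+b)$ with $x_v\notin J(u)$. Apply Theorem \ref{shen} in $I(u)/J(u)$, and then apply Lemma \ref{basic}(iii) successively to each $v\in T$. We obtain
\[
x_v=\sum_i\rho_{vi}p_i+r_v\quad(v\in T),\qquad
\sum_{v\in T}a(v)\rho_{vi}=\sum_{v\in T}b(v)\rho_{vi}=:n_i,
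\]
with $r_v\in J(u)$. After discarding some indices, we may assume that $n_i>0$ and $p_i\notin J(u)$ for all $i$.

No element of $I(u)\setminus J(u)$ is idempotent. Hence Lemma \ref{split}(i) lets us split off the summands $p_i$ one at a time. The only other vertices affected have their values in $J(u)$. Now let $m$ exceed all levels. For each $i$, merge the copies of $p_i$ just produced into a single vertex $p_i$ of level $m$. Raise by $m+1$ the level of every other vertex whose value is not in $J(u)$. This preserves $<$, since any vertex below one with value in $I(u)$ has its value in $J(u)$. We have found a subdivision $\alpha$ such that
\[
\alpha a=w+a',\qquad\alpha b=w+b',\qquad w=\sum_in_ip_i,
\]
where the vertices occurring in $a'$ and $b'$ have level less than $m$ and value in $J(u)$.

Since $x(a')\ll x(a')+x(w)$, (S4) gives an idempotent $o$ with $I(u)=I(o+x(w))$. By refinement, $I(u)$ is the sum of the ideals $I(x_v)\cap I(x_{v'})$ for $v\in\supp a$ and $v'\in\supp b$. So Lemma \ref{sep}(ii) gives $o=\sum_jo_j$, where each $o_j$ is a nonzero idempotent lying below some such $x_v$ and some such $x_{v'}$. We have
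\[
J(u)=\sum_iJ(p_i)+\sum_jJ(o_j).
\]
By Lemma \ref{split}(ii), we may assume that each vertex occurring in $a'+b'$ has its value in one of these summands.

Add the $o_j$ as vertices of level $m$, and define
\[
\beta q=\alpha q+\sum_{j\,:\,o_j\le x_q}o_j\qquad(q\in Q).
\]
This is again a subdivision. Indeed, $x_q$ absorbs the added terms; if $o_j\le x_c$ and $c\in D_q$, then $o_j\le x_q$; and the vertex $o_j$ belongs to both $D_{o_j}$ and $H_{o_j}$.

Both $\langle\beta a\rangle$ and $\langle\beta b\rangle$ are generated by the vertices $p_i$ and $o_j$. Moreover, $\beta a-\beta b$ differs from $a'-b'$ by an integer combination of the $o_j$. Lemma \ref{chartflux}, applied to $w+\sum_jo_j$, $a'$ and $b'$, now gives $\beta a\approx\beta b$ in a larger chart.
\end{proof}

\section{Regular rings from Toeplitz operators}

In this section and the next, $K$ is an algebraically closed field.

\begin{definitions}
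For $\lambda\in K$, let $F_\lambda=K((t-\lambda))$ with its usual topology. Write $F_\lambda=F_\lambda^+\oplus F_\lambda^-$, where $F_\lambda^+=K[[t-\lambda]]$ and $F_\lambda^-$ is spanned by the negative powers of $t-\lambda$.

A \emph{room} is a nonzero finite direct sum $W$ of spaces $F_\lambda^\pm$, with varying $\lambda$. \emph{Operators} are continuous $K$-linear maps. They are described by their matrices with respect to the powers of $t-\lambda$, and so they extend, with the same rank, to the corresponding rooms over any extension field. Let $W^\vee$ be the continuous dual of $W$. The operators of finite rank form a simple regular ring $\Fin(W)=W\otimes W^\vee$, whose idempotents are classified by their ranks.

Multiplication by $\phi\in K(t)$ on $F_\lambda$ commutes with the projection onto $F_\lambda^+$ up to finite rank. This is so because the operators with that property form an algebra which contains $t$ and is closed under inverses. Let $\phi_W$ be the operator on $W$ obtained by compressing $\phi$ to each summand $F^\pm_\lambda$. The map $\phi\mapsto\phi_W$ is multiplicative modulo $\Fin(W)$. On a summand $F_\lambda^\pm$, it is exactly multiplicative on the functions having no pole at $\lambda$.

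Finally, let $\delta_\lambda(W)$ be the number of summands $F_\lambda^-$ of $W$ minus the number of summands $F_\lambda^+$. This is the index of $(t-\lambda)_W$.
\end{definitions}

\begin{definitions}\label{standard}
Let $E=(E^0,E^1,r,s)$ be a finite directed graph. Suppose that each edge $e$ carries a room $W_e$ and an idempotent $p_e\in\Fin(W_e)$ of rank one. For $v\in E^0$, let $T_v$ be the algebra of all tuples
\[
\bigl(\phi,(A_e)_{s(e)=v}\bigr),\qquad\phi\in K(t),\quad A_e\in\phi_{W_e}+\Fin(W_e).
\]
We denote its unit by $v$, and regard $p_e$ as an element of $T_{s(e)}$. Put $S=\prod_vT_v$. Let $L$ be obtained from $S$ by adjoining universal elements $u_e=p_eu_er(e)$ and $u_e^*=r(e)u_e^*p_e$ with
\[
u_eu_e^*=p_e,\qquad u_e^*u_e=r(e)\qquad(e\in E^1).
\]
For $m\in\NN^{E^1}$, set $Z_m=\bigoplus_e(p_eS)^{m(e)}$ and $Z_m'=\bigoplus_e(r(e)S)^{m(e)}$. We use the same letter for an $S$-module and for the modules induced from it. Over $L$, the elements $u_e$ give a diagonal isomorphism $u_m\colon Z_m'\to Z_m$.

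The \emph{standard algebra} $R$ of these data is the universal localization of $L$ at all the maps $u_m^{-1}-a$, where $a\colon Z_m\to Z_m'$ is defined over $S$.
\end{definitions}

For $n\in\NN$, let $v_n\in T_v$ be the complement of a finite rank idempotent that has rank $n$ in each room $W_e$ with $s(e)=v$.

\begin{lemma}\label{toeplitz}
The ring $T_v$ is regular. The group $K_0(T_v)$ is presented by the generators $[v]$ and $[p_e]$, for $s(e)=v$, and the relations $\sum_e\delta_\lambda(W_e)[p_e]=0$, for $\lambda\in K$. Every finitely generated projective $T_v$-module is either a direct sum of modules $p_eT_v$, with unique multiplicities, or a generator. Generators with the same class in $K_0$ are isomorphic.

In particular, any given element of $V(T_v)$ is a sum of copies of $[v_n]$ and of the $[p_e]$, for all large $n$.
\end{lemma}

\begin{proof}
The ring $T_v$ is an extension of $K(t)$ by $\bigoplus_e\Fin(W_e)$. Hence it is regular \cite[Lemma 1.3]{G1}, and $V(T_v)$ is separative \cite[Theorem 4.2]{AGOP}. The group $K_1(K(t))$ is generated by the constants and the functions $t-\lambda$, so the exact sequence of $K$-theory gives the stated presentation.

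An idempotent matrix with nonzero image over $K(t)$ acts nontrivially in each room, since rooms are infinite-dimensional. It therefore generates the unit ideal. By separativity, stably isomorphic generators are isomorphic. The last assertion follows by comparing classes in $K_0$.
\end{proof}

The next proof combines linearization with the elimination of observable states from linear systems theory.

\begin{theorem}\label{regular}
Every standard algebra $R$ is regular, and $V(S)\to V(R)$ is surjective.
\end{theorem}

\begin{proof}
Let $X,Y$ be finitely generated projective $S$-modules. It suffices to show that the cokernel of any $R$-linear map $f\colon X\to Y$ is induced from a finitely generated projective $S$-module.

Call a map a \emph{transfer function} if it has the form $d+b(u_m^{-1}-a)^{-1}c$, with $a,b,c,d$ defined over $S$. Such maps are closed under sums, by taking block diagonal matrices. They are also closed under composition: the composite of two of them has the data
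\[
a=\begin{pmatrix}a_1&c_1b_2\\0&a_2\end{pmatrix},\quad
b=\begin{pmatrix}b_1&d_1b_2\end{pmatrix},\quad
c=\begin{pmatrix}c_1d_2\\c_2\end{pmatrix},\quad d=d_1d_2.
\]
Similarly, the maps $\gamma\sigma^{-1}\beta$, where $\beta,\gamma,\sigma$ are transfer functions and $\sigma$ is invertible over $R$, are closed under sums and composition. They include the generators of $R$, so $f$ has this form. Then $f$ has the same cokernel as the transfer function
$\left(\begin{smallmatrix}0&\gamma\\-\beta&\sigma\end{smallmatrix}\right)$.
In turn, a transfer function has the same cokernel as the \emph{pencil}
\[
\begin{pmatrix}d&b\\c&a-u_m^{-1}\end{pmatrix}\colon X\oplus Z_m\longrightarrow Y\oplus Z_m'.
\]
We treat pencils by induction on $\sum_em(e)$.

As $S$ is regular, $d$ is the direct sum of an isomorphism and a zero map. Eliminating the isomorphism leaves a pencil with the same $m$ and with $d=0$. If now $b=0$, the cokernel is $Y$, because $a-u_m^{-1}$ is invertible.

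Suppose that $b\ne0$. The $S$-module $Z_m$ is semisimple, with automorphism group $\prod_eGL_{m(e)}(K)$. These scalar matrices also act on $Z_m'$, compatibly with $u_m$. We may therefore assume that $m=m'+m''$, where $m''\ne0$ and $\ker b=Z_{m'}$. By regularity, $Y=Z_{m''}\oplus Y_1$, with $b$ the identity on $Z_{m''}$. The row of the pencil corresponding to this summand of $Y$ has the identity as its only nonzero entry. Deleting that row and the column of $Z_{m''}$ does not change the cokernel. What remains is a pencil
\[
X\oplus Z_{m'}\longrightarrow(Y_1\oplus Z'_{m''})\oplus Z'_{m'},
\]
to which the induction hypothesis applies.
\end{proof}

\begin{proposition}\label{positive}
Grade $L$ by giving $S$ degree $0$, each $u_e$ some positive degree, and $u_e^*$ the opposite degree. Let $X$ be a finitely generated projective $S$-module, and let $g\in\End_L(X)$ be a sum of terms of positive degree. Then $1-g$ is invertible over $R$.
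\end{proposition}

\begin{proof}
Sending each $y\in L$ of degree $n$ to $yz^n$ defines a homomorphism $L\to L((z))$. It inverts $u_m^{-1}-a=(1-au_m)u_m^{-1}$, so it extends to $R$.

The extension is injective. Otherwise, by Theorem \ref{regular}, it would kill a module induced from a nonzero projective $S$-module. But such a module is nonzero over $L$ by Theorem \ref{bergman}, and hence nonzero over $L((z))$.

Since $1-g$ is invertible over $L((z))$, it is not a zero divisor in the regular ring $\End_R(X)$. It is therefore a unit.
\end{proof}

\begin{proposition}\label{measure}
Let $x_v\in M$, for $v\in E^0$. Suppose that $x_{r(e)}\ll x_{s(e)}$ for all edges $e$, and that
\begin{equation}\label{index}
x_v+\sum_{s(e)=v}\delta_\lambda(W_e)^+x_{r(e)}=x_v+\sum_{s(e)=v}\delta_\lambda(W_e)^-x_{r(e)}
\end{equation}
for all $v$ and $\lambda$. Then there is a homomorphism $\mu\colon V(R)\to M$ with $\mu[v]=x_v$. Moreover, any homomorphism $V(R)\to M$ is determined by its values on the classes $[v]$.
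\end{proposition}

We call a homomorphism obtained in this way a \emph{measure} on $R$.

\begin{proof}
We first define $\mu$ on $V(T_v)$. On sums of the $[p_e]$, we use the rule $\mu[p_e]=x_{r(e)}$.

Let $G$ be the Grothendieck group of $I(x_v)$. By separativity, the elements that generate $I(x_v)$ embed in $G$. If $k\ll x_v$, then $x_v=w+2k$ for some $w$, and so $x_v-k\in G$ is represented by the generator $w+k$. Now let $P$ be a projective generator with class $n[v]+\sum_eg_e[p_e]$, where $n\ge1$ and $g_e\in\ZZ$. Define $\mu[P]$ to be the generator of $I(x_v)$ representing $nx_v+\sum_eg_ex_{r(e)}$. By \eqref{index} and Lemma \ref{toeplitz}, this is well defined and additive.

By Theorem \ref{bergman}, the resulting map on $V(S)$ factors through $V(L)$. Projective $S$-modules that become isomorphic over $R$ also become isomorphic over $L((z))$, through the homomorphism in the previous proof. By Lemma \ref{laurent} and Theorem \ref{regular}, $\mu$ factors through $V(R)$.

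For the last assertion, Lemma \ref{toeplitz} and Theorem \ref{regular} show that each $y\in V(R)$ satisfies $y+k=a$ for some sums $k,a$ of classes $[v]$ with $k\le y$. Separativity of $M$ then determines the image of $y$.
\end{proof}

\section{Maps between standard algebras}

\begin{definition}
Let $\F$ be a subset of a $K$-algebra. A map from $\F$ to another $K$-algebra is a \emph{partial homomorphism} if it preserves all relations $a+b=c$, $ab=c$ and $\lambda a=c$ (with $\lambda\in K$) that hold among members of $\F$.
\end{definition}

\begin{lemma}\label{finite}
Let $\F\subseteq T_v$ be finite, with $v\in\F$. There is a number $N$ with the following property. Suppose that numbers $m_e\in\NN$, for $s(e)=v$, satisfy $\sum_em_e\delta_\lambda(W_e)=0$ for all $\lambda$. Then there is a unital partial homomorphism $\F\to\MM_n(K)$, with $n\le N\sum_em_e$, under which each finite rank idempotent in $\F$ has the same rank as it has on $W=\bigoplus_eW_e^{m_e}$.
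\end{lemma}

\begin{proof}
By Gordan's lemma, the vectors $(m_e)$ in question form a finitely generated monoid. Since we can take direct sums, it suffices to treat a single nonzero vector, with no bound on $n$.

The summands of $W$ can be paired so that $W$ becomes a direct sum of spaces $F_\lambda$. Thus $W$ and $W^\vee$ are vector spaces over $K(t)$. Each member of $\F$ acts on $W$ as $\phi+k$, where $\phi\in K(t)$ and $k\in W\otimes W^\vee$. Choose a subalgebra $\Gamma=K[t,1/g]$ containing all these $\phi$. Choose finite-dimensional subspaces $U\subseteq W$ and $U'\subseteq W^\vee$ such that all these $k$ lie in $U\otimes U'$. The $\Gamma$-modules $Y=\Gamma U$ and $Y'=U'\Gamma$ are finitely generated and torsion-free, and hence free.

Let $(\eta_j)$ be a basis of $Y'$. If $\eta=\sum_j\eta_j\gamma_j\in U'$ and $\xi\in U$, then $\eta(\xi)=\sum_j\eta_j(\gamma_j\xi)$. All vectors $\gamma_j\xi$ arising in this way lie in a finite-dimensional subspace $U_1$ of $Y$. Choose a nonzero $h\in\Gamma$ with $U_1\cap hY=0$, and put $\overline Y=Y/hY$. This space is finite-dimensional.

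Extend each $\eta_j|_{U_1}$ to a functional $\bar\eta_j$ on $\overline Y$. The rule $\eta_j\mapsto\bar\eta_j$ defines a $\Gamma$-linear map $Y'\to\overline Y^*$ such that $\bar\eta(\bar\xi)=\eta(\xi)$ for $\eta\in U'$ and $\xi\in U$. We obtain a map of $\Gamma$-bimodules $Y\otimes Y'\to\End_K(\overline Y)$, written $k\mapsto\bar k$. On $U\otimes U'$ it is multiplicative and preserves the ranks of idempotents. The required map is $\phi+k\mapsto\phi+\bar k$.
\end{proof}

\begin{theorem}\label{lifting}
Let $R$ be a standard algebra over $K$, and let $\F\subseteq\MM_\infty(R)$ be finite. There are a finite system of equations $\E$ and, for each idempotent $p\in\F$, a linear form $\ell_p$ over $\NN$ in the unknowns of $\E$, with the following properties.
\begin{enumerate}[{\rm (i)}]
\item $\E$ has a solution $\by_0$ in $V(R)$ such that $\ell_p(\by_0)=[p]$ for all $p$.
\item Let $\by$ be a solution of $\E$ in $M$, and let $y_*\in M$. Then there are a standard algebra $R'$ over an extension of $K$, a measure $\mu'\colon V(R')\to M$ whose image contains $y_*$, and a partial homomorphism $\varphi\colon\F\to\MM_\infty(R')$ such that $\mu'[\varphi(p)]=\ell_p(\by)$ for all $p$. Moreover, $\varphi(p)\sim\varphi(p')$ whenever $\ell_p(\by)=\ell_{p'}(\by)$.
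\item Suppose that the smallness relation is absorption, and that $\by=\mu(\by_0)$ for a measure $\mu$ on $R$. Then $\varphi$ can be chosen to extend to a $K$-algebra homomorphism $\MM_\infty(R)\to\MM_\infty(R')$ with $\mu'\circ V(\varphi)=\mu$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Step 1: the system $\E$.} By Lemma \ref{toeplitz} and Theorem \ref{regular}, there is a number $N_0$ such that every idempotent in $\F$ is equivalent to an orthogonal sum of idempotents $v$ and $v_{N_0}$, with $v\in E^0$. Express the members of $\F$, and matrices implementing these equivalences, in terms of the generators of $R$.

The equivalences, and the relations among the members of $\F$, follow from finitely many defining relations of $R$. Hence there are finite sets $\F_v\subseteq T_v$, containing $v$, $v_{N_0}$ and the $p_e$ with $s(e)=v$, such that the following data yield a partial homomorphism on $\F$ preserving these equivalences:
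\begin{enumerate}[(a)]
\item unital partial homomorphisms $\varphi\colon\F_v\to\End_{R'}(P_v)$, where the $P_v$ are finitely generated projective modules;
\item isomorphisms $\varphi(u_e)$ from $P_{r(e)}$ onto the image of $\varphi(p_e)$, such that $1-\varphi(a)\varphi(u_m)$ is invertible for each of the finitely many maps $a$ involved.
\end{enumerate}

Choose $N\ge\max(N_0,2)$ that satisfies Lemma \ref{finite} for all the sets $\F_v$. The system $\E$, in unknowns $y_v$ and $z_v$, is
\begin{gather}
y_v=z_v+N\sum_{s(e)=v}y_{r(e)},\qquad y_{r(e)}\le z_{s(e)},\label{E1}\\
z_v+\sum_{s(e)=v}\delta_\lambda(W_e)^+y_{r(e)}=z_v+\sum_{s(e)=v}\delta_\lambda(W_e)^-y_{r(e)}.\label{E2}
\end{gather}
Only finitely many $\lambda$ give nontrivial equations. To $v$ we assign the form $y_v$, and to $v_{N_0}$ the form $z_v+(N-N_0)\sum_{s(e)=v}y_{r(e)}$. Adding these gives the forms $\ell_p$. Taking $y_v=[v]$ and $z_v=[v_N]$ proves (i).

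\smallskip
\emph{Step 2: a chart.} Let $\by$ be a solution in $M$. Add to $\E$ those equations $\ell_p=\ell_{p'}$ that $\by$ satisfies. In case (iii), add also the inequalities $z_{s(e)}+y_{r(e)}\le z_{s(e)}$. These hold because $z_v$ and $y_v$ generate the same ideal.

Apply Theorem \ref{charts} to $\by$ together with $y_*$. We get a chart $Q$ and vectors $\alpha_v,\beta_v\in\NN^Q$ representing $y_v,z_v$. Put
\[
\gamma_v=\sum_{s(e)=v}\alpha_{r(e)},\qquad h_{v,\lambda}=\sum_{s(e)=v}\delta_\lambda(W_e)\alpha_{r(e)}.
\]
By \eqref{E1} and \eqref{E2},
\[
\alpha_v\approx\beta_v+N\gamma_v,\qquad
\langle\gamma_v\rangle\subseteq\langle\beta_v\rangle=\langle\alpha_v\rangle,\qquad
h_{v,\lambda}\in H(\beta_v).
\]
In particular, $h_{v,\lambda}(c)=0$ whenever $c\notin D(\beta_v)$.

Call an edge $e$ of $E$ \emph{small} if $\alpha_{r(e)}$ is supported in $D(\beta_{s(e)})$. In case (iii), the added inequalities make every edge small. In general, every edge on a cycle is small. Indeed, $\langle\beta_v\rangle$ is constant along the cycle. For $c\notin D(\beta_v)$, the first relation above then gives $\alpha_{s(e)}(c)\ge2\alpha_{r(e)}(c)$ for every edge $e$ of the cycle, so all these coordinates vanish.

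\smallskip
\emph{Step 3: the algebra $R'$.} Write $\beta_v=\sum_{j\in\Lambda_v}q_j$, where $q_j\in Q$ and the index sets $\Lambda_v$ are disjoint. Write
\[
h_{v,\lambda}=\sum_{j\in\Lambda_v}h_{j,\lambda},\qquad h_{j,\lambda}\in H_{q_j},
\]
with almost all terms zero. Let $K'$ be an algebraic closure of the rational function field $K(\tau)$, and let the $\tau_j$ be distinct positive powers of $\tau$. The cosets $K$ and $K+\tau_j$ are pairwise disjoint. We define a graph with vertex set $Q$, with rooms over $K'$, and with two kinds of edges.

For $q\in Q$ and $c\in D_q$, there is one edge of the \emph{first kind} from $q$ to $c$. Its room $W_{q,c}$ involves only points $\lambda\in K$. We choose these rooms so that, for each $q$, the vectors $(\delta_\lambda(W_{q,c}))_{c\in D_q}$ generate $H_q$.

For each $j$ and each $c\in D_{q_j}$, there is an edge $(j,c)$ of the \emph{second kind} from $q_j$ to $c$. To define its room, first choose rooms $U_{j,c}$ over $K'$, involving only points $\lambda\in K$, with $\delta_\lambda(U_{j,c})=h_{j,\lambda}(c)$. For $c\in D(\beta_v)$, let $U_{v,c}$ be the direct sum of the $U_{j,c}$ with $j\in\Lambda_v$ and $c\in D_{q_j}$. Then $\delta_\lambda(U_{v,c})=h_{v,\lambda}(c)$. After adding enough pairs $F_\lambda^+\oplus F_\lambda^-$ to one of the $U_{j,c}$, we can regroup the summands as
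\begin{equation}\label{regroup}
U_{v,c}=\bigoplus_{s(e)=v}W_e^{\,\alpha_{r(e)}(c)}\ \oplus\ \bigoplus_iF_{\lambda_i},
\end{equation}
all spaces being taken over $K'$. The room of the edge $(j,c)$ is the translate of $U_{j,c}$ in which each point $\lambda$ is replaced by $\lambda+\tau_j$. We identify it with $U_{j,c}$, so that $\phi(t-\tau_j)$ acts on it as $\phi$ acts on $U_{j,c}$.

Let $T_q'$, $L'$ and $R'$ be the algebras that Definitions \ref{standard} attach to these data. For each $q$ and each point of $K'$, the corresponding vector of indices belongs to $H_q$. Proposition \ref{measure} therefore gives a measure $\mu'$ with $\mu'[q]=x_q$. Its image contains $y_*$.

\smallskip
\emph{Step 4: isomorphisms over $L'$.} For $a\in\NN^Q$, put $P(a)=\bigoplus_q(qL')^{a(q)}$. We claim that if $a\approx b$, then $P(a)\cong P(b)$ by an isomorphism that involves no generator $u_e$ or $u_e^*$ of the second kind.

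Write $a-b=\sum_{q\in\supp a}h_q$ with $h_q\in H_q$, and put $k^\pm=\sum_qh_q^\pm$. Choose an idempotent $f_q\in T_q'$ of rank $h_q^+(c)$ in each room $W_{q,c}$ and of rank zero elsewhere. By Lemma \ref{toeplitz},
\[
qL'\cong(q-f_q)L'\oplus P(h_q^-).
\]
Placing each $f_q$ in one summand of $P(a)$, we get an idempotent $f$ whose image is isomorphic to $P(k^+)$. Its complement in $P(a+k^-)=P(b+k^+)$ is isomorphic to $P(a)$.

The vector $k^+$ is supported in $D(a)=D(b)$. Since rooms are infinite-dimensional, the rooms of the first kind in $P(b)$ contain a finite rank idempotent $f'$, orthogonal to $f$, whose image is also isomorphic to $P(k^+)$. The complement of $f'$ in $P(b+k^+)$ is isomorphic to $P(b)$. Equivalent orthogonal idempotents have equivalent complements, and the claim follows.

\smallskip
\emph{Step 5: the data {\rm(a)}.} Set $P_v=P(\beta_v)\oplus P(N\gamma_v)$. We begin by letting all of $T_v$ act on $P(\beta_v)=\bigoplus_{j\in\Lambda_v}q_jL'$.

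Finite rank operators between the summands of $U_{v,c}$ act on this module as follows. Let $e=(i,c)$ and $e'=(j,c)$, and write $p_e=\xi_e\otimes\eta_e$ and $p_{e'}=\xi_{e'}\otimes\eta_{e'}$. Send the operator $\xi\otimes\eta\colon U_{j,c}\to U_{i,c}$ to
\[
(\xi\otimes\eta_e)\,u_eu_{e'}^*\,(\xi_{e'}\otimes\eta)\in q_iL'q_j.
\]
This rule respects composition and multiplication by the algebras $T'_{q_j}$. For $i=j$ it is the inclusion $\Fin(U_{j,c})\subseteq T'_{q_j}$.

Now let $A=(\phi,(A_e))\in T_v$. On the $j$th summand of $P(\beta_v)$, take the element of $T'_{q_j}$ given by the function $\phi(t-\tau_j)$ and its compressions. On $U_{v,c}$, let $A$ act through \eqref{regroup}, by $A_e$ on the copies of $W_e$ and by multiplication by $\phi$ on the spaces $F_{\lambda_i}$. This action differs from the sum of the compressions by an operator of finite rank. We add these differences, for all $c\in D(\beta_v)$, using the rule above.

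The result is multiplicative in $A$. This is clear on the rational functions and on the spaces $U_{v,c}$. Every other room in the $j$th summand involves only points outside $K+\tau_j$. At those points $\phi(t-\tau_j)$ has no pole, so compression is multiplicative there. We have thus defined a unital homomorphism $T_v\to\End_{L'}(P(\beta_v))$.

On $P(N\gamma_v)$ we act by scalar matrices, separately on each summand $(cL')^{N\gamma_v(c)}$. If $c\in D(\beta_v)$, let $A$ act as the scalar $\phi(\tau)$. If $c\notin D(\beta_v)$, then $h_{v,\lambda}(c)=0$ for all $\lambda$, so Lemma \ref{finite} applies with $m_e=\alpha_{r(e)}(c)$. We use the resulting partial homomorphism on $\F_v$, enlarged to size $N\gamma_v(c)$ by copies of $A\mapsto\phi(\tau)$.

This defines $\varphi$ on $\F_v$. Counting ranks, we find that the images of $\varphi(p_e)$ and $\varphi(v_{N_0})$ are isomorphic to
\begin{equation}\label{classes}
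P(\alpha_{r(e)})\qquad\text{and}\qquad P\bigl(\beta_v+(N-N_0)\gamma_v\bigr),
\end{equation}
respectively.

\smallskip
\emph{Step 6: the data {\rm(b)}.} Step 4 provides isomorphisms $\theta_v\colon P_v\to P(\alpha_v)$. Grade $L'$ by giving degree $1$ to the edges of the first kind and degree $d$ to those of the second kind. All the maps $\varphi(A)$ of Step 5 have degree $0$. The degrees occurring in the $\theta_v$ do not depend on $d$, so we may choose $d>0$ such that they all exceed $-d$.

Let $\iota_e$ be an isomorphism from $P(\alpha_{r(e)})$ onto the image of $\varphi(p_e)$, and set $\varphi(u_e)=\iota_e\theta_{r(e)}$. If $e$ is small, then $\varphi(p_e)$ lies entirely in the spaces $U_{s(e),c}$, and we take $\iota_e$ homogeneous of degree $d$. In that case all terms of $\varphi(u_e)$ have positive degree.

Consider $1-\varphi(a)\varphi(u_m)$, acting on $\bigoplus_eP_{r(e)}^{m(e)}$. The component of $\varphi(a)\varphi(u_m)$ from a summand indexed by $e$ to one indexed by $e'$ vanishes unless $r(e')=s(e)$. Group the summands according to the strongly connected component of $E$ containing $r(e)$. The map is then block triangular, and its diagonal blocks involve $\varphi(u_e)$ only for edges $e$ on cycles. Those edges are small, so Proposition \ref{positive} shows that the diagonal blocks are invertible over $R'$. This completes the data (b).

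By \eqref{classes} and the isomorphisms $\theta_v$, the image of $\varphi(p)$ is isomorphic to $P(\ell_p(\alpha,\beta))$ for each idempotent $p\in\F$. Hence $\mu'[\varphi(p)]=\ell_p(\by)$. If $\ell_p(\by)=\ell_{p'}(\by)$, then $\ell_p(\alpha,\beta)\approx\ell_{p'}(\alpha,\beta)$, and Step 4 gives $\varphi(p)\sim\varphi(p')$. This proves (ii).

In case (iii), all edges are small, so Lemma \ref{finite} is not used. Thus $\varphi$ is a homomorphism on each $T_v$, and Step 6 applies to every map $a$. We obtain a homomorphism $R\to\End_{R'}(\bigoplus_vP_v)$, and hence one on $\MM_\infty(R)$. The maps $\mu'\circ V(\varphi)$ and $\mu$ agree on the classes $[v]$, so they are equal by Proposition \ref{measure}.
\end{proof}

\section{Realization theorems}

If $A$ is a regular ring and $p\in\MM_\infty(A)$ is an idempotent, then $p\MM_\infty(A)p$ is a unital regular ring whose monoid is $I([p])$. Consequently, in both theorems below, a monoid with a given order-unit $u$ can be realized by a unital algebra in such a way that $[1]$ corresponds to $u$.

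\begin{theorem}\label{tame}
Let $M$ be a countable conical refinement monoid on which absorption is a smallness relation; for instance, let $M$ be tame. For every field $k$, there is a regular $k$-algebra $A$ with $V(A)\cong M$.
\end{theorem}

\begin{proof}
Tame monoids satisfy the hypothesis by Proposition \ref{absorption}. Begin with the standard algebra $R_0=\bar k(t)$, given by one vertex and no edges, and with any measure $\mu_0$. Theorem \ref{lifting}(iii) produces standard algebras $R_n$, measures $\mu_n$ and compatible homomorphisms $\MM_\infty(R_n)\to\MM_\infty(R_{n+1})$.

At each step we can put a prescribed element of $M$ into the image of the measure. We can also identify a prescribed pair of elements of $V(R_n)$ having the same measure. Each $V(R_n)$ is countable, by Lemma \ref{toeplitz} and Theorem \ref{regular}, so all these tasks can be arranged in a single sequence. Then $A=\varinjlim\MM_\infty(R_n)$ is regular, and the induced map $V(A)=\varinjlim V(R_n)\to M$ is bijective.
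\end{proof}

\begin{theorem}\label{main}
Let $M$ be a countable, almost unperforated, conical refinement monoid in which properly infinite elements lift. For every countable field $k$, finite or infinite, there is a countable regular $k$-algebra $A$ with $V(A)\cong M$.
\end{theorem}

\begin{proof}
Give $M^*$ the smallness relation of Proposition \ref{ultra}, and enumerate $M$ and $k$. We construct standard algebras $R_n$ over extensions of $k$, measures $\mu_n\colon V(R_n)\to M^*$, finite sets $\F_n\subseteq\MM_\infty(R_n)$ and partial homomorphisms $\varphi_n\colon\F_n\to\F_{n+1}$. Take $R_0$ and $\mu_0$ as in the previous proof, and $\F_0=\{0\}$.

Given $\F_n$, take the system $\E$ of Theorem \ref{lifting}. Add the condition $\ell_p=\mu_n[p]$ for each idempotent $p\in\F_n$ whose measure lies in $M$. This finite system has its parameters in $M$, and it has the solution $\mu_n(\by_0)$ in $M^*$. It therefore has a solution $\by$ in $M$.

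Apply Theorem \ref{lifting}(ii), over $M^*$, to $\by$ and the $n$th element of $M$. This gives $R_{n+1}$, $\mu_{n+1}$ and $\varphi_n$. For each idempotent $p\in\F_n$, the measure of $\varphi_n(p)$ lies in $M$, and it equals $\mu_n[p]$ if the latter was already in $M$. Two such images with the same measure are equivalent.

Choose a finite set $\F_{n+1}$ containing $\varphi_n(\F_n)$ together with:
\begin{enumerate}[(a)]
\item the sums and products of pairs of members of $\varphi_n(\F_n)$, and their multiples by the first $n$ elements of $k$;
\item for each $a\in\varphi_n(\F_n)$, an element $b$ with $aba=a$;
\item an idempotent whose measure is the $n$th element of $M$;
\item for each pair of equivalent idempotents in $\varphi_n(\F_n)$, elements implementing an equivalence;
\item for each pair of idempotents in $\varphi_n(\F_n)$, orthogonal idempotents equivalent to them, and elements implementing these equivalences.
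\end{enumerate}

Let $A$ be the direct limit of the sets $\F_n$. By (a), it inherits addition, multiplication and multiplication by scalars from $k$. Any given computation takes place inside some $\F_n$, so $A$ is a countable $k$-algebra. It is regular by (b).

Over a regular ring, every idempotent matrix is equivalent to a diagonal one. By (e), every element of $V(A)$ is therefore represented by an idempotent of $A$. Such an idempotent comes from an idempotent in some $\F_n$, and the measures of its successive images are eventually constant and lie in $M$. This value respects equivalence and orthogonal sums, so it defines a homomorphism $V(A)\to M$. The homomorphism is surjective by (c), and injective by (d) and the choice of the $\varphi_n$.
\end{proof}

Our first corollary extends the realization theorem of \cite{AGP} from simple rings to the purely infinite rings of \cite{AGPS}.

\begin{corollary}
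Let $k$ be any field and $M$ a countable monoid. The following conditions are equivalent.
\begin{enumerate}[{\rm (i)}]
\item $M\cong V(A)$ for some purely infinite regular $k$-algebra $A$.
\item $M$ is a conical refinement monoid, and $2x\le x$ for all $x\in M$.
\end{enumerate}
\end{corollary}

\begin{proof}
By \cite[Corollaries 3.14 and 5.8]{AGPS}, a regular ring is purely infinite if and only if all its nonzero idempotents are properly infinite. Since the classes of these idempotents generate the monoid, the result follows from Proposition \ref{absorption} and Theorem \ref{tame}.
\end{proof}

The next corollary allows $K_0$ to have torsion, which ultramatricial algebras do not.

\begin{corollary}
Let $k$ be a countable field.
\begin{enumerate}[{\rm (i)}]
\item Let $(G,u)$ be a countable interpolation group with order-unit, such that $G^+$ is almost unperforated. Then $(G,u)\cong(K_0(A),[1])$, as ordered groups with order-unit, for some unit-regular $k$-algebra $A$.
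\item Every countable, simple, almost unperforated, conical refinement monoid is isomorphic to $V(A)$ for some simple regular $k$-algebra $A$.
\end{enumerate}
\end{corollary}

\begin{proof}
Suppose that $2y\le y+c$. In $G^+$ this gives $y\le c$, so the lifting condition holds with $p=0$. In a simple monoid, take $p=y$ if $c=0$ and $p=0$ otherwise. Thus Theorem \ref{main} applies in both cases. A unital regular ring with cancellative monoid is unit-regular \cite[Theorem 4.5]{G1}, and the ideals of a regular ring correspond to those of its monoid.
\end{proof}

\begin{remarks}
(a) The field in Theorem \ref{main} cannot be allowed to be uncountable. The wild monoid $\mathcal M$ of \cite{AG1,AG2} is unperforated, and none of its quotients has a properly infinite element, so it satisfies our hypotheses. It is not realizable over any uncountable field \cite{AG2}.

(b) Properly infinite elements do not always lift. Among the multiplier rings considered in \cite[Section 4]{AGPS}, those with finite scale have a faithful state on their monoid and yet a purely infinite corona. Our argument uses the lifting condition only through (S4).
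\end{remarks}

\begin{problem}
Is every countable almost unperforated conical refinement monoid isomorphic to $V(A)$ for some regular ring $A$?
\end{problem}

\end{document}
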